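\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\bG}{\mathbf G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\title{Large Nielsen Irredundant Generating Sets in Higher Rank Arithmetic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that for $d\ge3$ and every sufficiently large $n$, the group $\SL_d(\Z)$ has a generating $n$-tuple from which no generator can be removed, even after Nielsen transformations. In particular its product replacement graphs are disconnected for all large $n$, in contrast with those of its finite simple quotients. The same holds for the $S$-integral points of every simply connected simple Chevalley group not of type $A_1$ or $B_2$.

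The tuples define primitive-stable representations of $F_n$ whose image is the whole arithmetic group. They are obtained by bending a hyperbolic surface with one cone point, of angle $4\pi/3$, along elements of the commensurator.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated group. A generating $n$-tuple of $\Gamma$ is the same as an epimorphism $\rho:F_n\to\Gamma$. It is \emph{Nielsen redundant} if some proper free factor of $F_n$ is mapped onto $\Gamma$, and \emph{Nielsen irredundant} otherwise. The \emph{Nielsen redundancy rank} is
\[
\mu(\Gamma)=\sup\{n:\Gamma\text{ has a Nielsen irredundant generating $n$-tuple}\}.
\]
For topological and algebraic groups one replaces surjectivity by density or Zariski density.

Wiegold's conjecture predicts that $\mu=2$ for non-abelian finite simple groups; see \cite{Lub,Gel} for this conjecture and its relatives. For groups of Lie type, $\mu$ is at least bounded in terms of the Lie rank \cite{AG}. Cohen and Vigdorovich \cite{CV} proved such a bound for complex simple algebraic groups and for compact Lie groups; see also \cite{CDM}. In the other direction, building on Minsky \cite{Min}, they proved that $\mu=\infty$ for every non-amenable connected Lie group.

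Arithmetic groups lie between these two results. The upper bound in \cite{CV} comes from reducing generating sets of arithmetic groups modulo primes, and it shows that large generating sets of $\SL_d(\Z)$ are always Zariski redundant. The lower bound comes from a small perturbation, which is impossible in a discrete group. Our main result decides which behaviour prevails.

\begin{thm}\label{thm:main}
Let $\bG$ be a simply connected simple Chevalley group, not of type $A_1$ or $B_2=C_2$. Let $\mathcal O$ be a ring of $S$-integers in a number field $K$, and put $\Gamma=\bG(\mathcal O)$. For every sufficiently large $n$ there is an epimorphism $\rho:F_n\to\Gamma$ which maps every proper free factor of $F_n$ isomorphically onto a subgroup of infinite index. In particular, $\mu(\Gamma)=\infty$.
\end{thm}

For example, $\SL_3(\Z)$ has a generating tuple of every large size $n$ such that, after any sequence of Nielsen transformations, any $n-1$ of the entries freely generate a free group. By \cite[Theorem 1.3]{CV}, some of these free groups are Zariski dense. Some hypothesis on the type is needed, since Grushko's theorem gives $\mu(\mathrm{PSL}_2(\Z))=2$.

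Nielsen redundancy is invariant under $\mathrm{Aut}(F_n)$, and redundant tuples exist as soon as $n$ exceeds the minimal number of generators. So the analogue of Wiegold's conjecture fails for these groups, however many generators are allowed.

\begin{cor}
For $\Gamma$ as above and every sufficiently large $n$, the product replacement graph on the generating $n$-tuples of $\Gamma$ is disconnected.
\end{cor}

The obstruction to redundancy is geometric. Call an element of $F_n$ \emph{separable} if it lies in a proper free factor. Write $\sigma_1\ge\dots\ge\sigma_N$ for singular values. We call $\rho:F_n\to\GL_N(\C)$ \emph{$r$-primitive-stable} if there are $c,C>0$ such that
\begin{equation}\label{eq:ps}
\log\frac{\sigma_r(\rho(u))}{\sigma_{r+1}(\rho(u))}\ge c|u|-C
\end{equation}
for every subword $u$ of a cyclically reduced separable word. The usual definition \cite{Min,KK,CV} asks this only for subwords of powers of cyclically reduced primitive words, so ours implies it.

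\begin{thm}\label{thm:ps}
Fix an embedding $K\subset\C$ and a faithful representation $\bG\to\GL_N$. The epimorphisms of Theorem \ref{thm:main} can be chosen $r$-primitive-stable for some $r$. For the standard representation of $\SL_d$ one can take $r=1$.
\end{thm}

Thus a higher rank lattice can be the image of a primitive-stable representation of any large rank. Taking $\mathcal O=\Z[1/2]$ gives dense primitive-stable representations into $\bG(\R)$ for all large $n$; the construction in \cite[Section 5]{CV} is for even $n$.

To our knowledge, $\mu$ was not previously known to be infinite for any higher rank lattice. Noskov and Evans gave the first groups with $\mu$ larger than the minimal number of generators (see \cite{Lub}). Minsky and Moriah \cite{MM} constructed primitive-stable representations of unbounded rank onto Kleinian groups of bounded rank, but their target varies with $n$. Over $p$-adic fields, redundancy in $\mathrm{PSL}_2$ is studied in \cite{Gla,GL}.

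The proof starts from a closed hyperbolic surface with one cone point $p$ of angle $4\pi/3$, and takes $F_n$ to be the fundamental group of the complement of $p$. This angle plays two roles. It is less than $2\pi$, so a path which winds at most about once around $p$ does not double back; by Whitehead's lemma, this covers all separable elements. It is also twice the angle $2\pi/3$ of an orbifold point, so the surface double covers an orbifold and its holonomy is already onto the orbifold group. Consequently, when we bend the surface by matrices $z_1,\dots,z_t$ in succession, we can recover the product $z_1\cdots z_t$ inside the image. This gives a general criterion, Theorem \ref{thm:crit}.

The use of Whitehead's lemma at a puncture is due to Minsky \cite{Min}. Branched covers of this kind are the almost orbifold covers used by Dutra and Weidmann to describe generating tuples of Fuchsian groups \cite{DW}. Bending goes back to Thurston and to Johnson and Millson \cite{JM}, and was used to construct thin subgroups of lattices by Ballas and Long \cite{BL}.

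Our argument uses torsion in $\Gamma$. It does not cover torsion-free congruence subgroups or $\mathrm{Sp}_4(\Z)$, and we do not estimate how large $n$ must be.

\section{Hyperbolic Surfaces}

\subsection{A Triangle Group}

Let $q=x^2+y^2-3z^2$. This form is anisotropic over $\Q$. The group $H=\SO(q)(\R)$ acts on the space $\Hy$ of negative lines as its full isometry group. The reflections in
\[
(1,-1,0),\qquad(0,1,0),\qquad(-3,0,-1)
\]
are integral, and their mirrors bound a triangle with angles $\pi/2,\pi/4,\pi/6$. Let $\Delta<\SO(q)(\Z)$ be generated by the negatives of these three reflections. It is the symmetry group of the tiling of $\Hy$ by regular right-angled hexagons. Being cocompact, it has finite index in $\SO(q)(\Z)$ and is Zariski dense in $\SO(q)$.

An \emph{axis} will mean the axis of a translation in $\Delta$. If $e\in\Q^3$ and $q(e)>0$, then the geodesic $e^\perp$ is an axis by Pell's equation, and the translations along it fix $e$. Any axis can be moved into any neighbourhood of any point of $\partial\Hy$ by an element of any given finite index subgroup of $\Delta$.

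A \emph{$\Delta$-surface} is a hyperbolic surface with an atlas whose transition maps lie in $\Delta$. Suppose that two $\Delta$-surfaces contain two-sided simple closed geodesics, both identified with $A/\langle h\rangle$, where $h$ is a translation along an axis $A$. We may cut along both curves and glue each side of the first to the opposite side of the second. We call this \emph{cross-gluing}. The result is a $\Delta$-surface, and Euler characteristics add. It is connected if the two surfaces remain connected after cutting. The same operation applies to orbifolds.

\subsection{Blocks}

\begin{lem}\label{lem:block}
Let $\Pi<\Delta$ be torsion-free, orientation-preserving and of finite index, and let $L>0$. Let $h_0,\dots,h_s\in\Pi$ be non-trivial, with axes $A_0,\dots,A_s$ at pairwise distance greater than $2L$. For every large $j$ there is a finite index subgroup $\Pi'<\Pi$ such that the curves $A_i/\langle h_i^j\rangle$ embed in $\Hy/\Pi'$, have disjoint embedded $L$-collars, and have connected complement.

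If the closed $L$-neighbourhoods of $A_1,\dots,A_s$, with their endpoints, lie in the interior of a fundamental strip for $\langle h_0\rangle$, then the same holds with $h_0$ in place of $h_0^j$.
\end{lem}

We call $\Hy/\Pi'$, with these curves, a \emph{block}. A fundamental strip is understood to be bounded by perpendiculars to the axis.

\begin{proof}
For each $i$ take a fundamental strip for $\langle h_i^j\rangle$, centred at a fixed point of $A_i$. In the second case, use the given strip for $h_0$. For large $j$ the complementary half-planes are pairwise disjoint, and those belonging to $A_i$ miss the $L$-neighbourhoods of the other axes. So our elements generate a Schottky group $J$, and the $L$-collars embed disjointly in $\Hy/J$. By Scott's theorem \cite{Sco}, any compact subset of $\Hy/J$ embeds in some intermediate finite cover $M$ of $\Hy/\Pi$. Choose $M$ so that the collars embed.

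Every component of the complement of the curves in $M$ has positive genus when $j$ is large. Indeed, a planar component has at least three and at most $2s+2$ boundary curves. It therefore has area at most $4\pi s$, and it contains half of the collar of a curve with $i\ge1$. The area of that half-collar grows linearly in $j$.

Hence some class in $H^1(M;\Z/2)$ vanishes on all the curves and is non-zero on each complementary component. In the associated double cover, each curve has two lifts and each component has connected preimage. Removing one lift of each curve leaves this cover connected.
\end{proof}

\subsection{A Surface with One Cone Point}

Call an orientation-preserving finite index subgroup $\Lambda<\Delta$ \emph{admissible} if $\Hy/\Lambda$ has positive genus and exactly six cone points, of orders $2,2,2,2,2,3$. A non-separating simple closed curve in such an orbifold is represented by a simple closed geodesic which avoids the cone points.

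\begin{lem}\label{lem:tf}
Let $\Lambda$ be admissible, and let $h\in\Lambda$ represent a non-separating simple closed geodesic. Then $h$ lies in a torsion-free subgroup of finite index in $\Lambda$.
\end{lem}

\begin{proof}
The quotient of $\Lambda$ by the normal closure of $h$ is the free product of $\Z$ and a Fuchsian group with the same six cone groups. Take the preimage of a torsion-free normal subgroup of finite index.
\end{proof}

\begin{lem}\label{lem:far}
For every $L>0$ there is an admissible $\Lambda$ such that the lifts to $\Hy$ of the cone point of order $3$ are at pairwise distance greater than $L$.
\end{lem}

\begin{proof}
We first find one admissible group. The orientation-preserving subgroup of $\Delta$ has signature $(0;2,4,6)$. It maps onto $\Z/2$ by sending the generators of orders $4$ and $6$ to the non-trivial element. The kernel is
\[
\langle x_1,x_2,x_3,w\mid x_i^2=w^3=x_1x_2x_3w=1\rangle.
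\]
We let this group act on $19$ points. Put
\[
w=(1\,2\,3)(4\,5\,6)\cdots(16\,17\,18),\qquad x=(3\,4)(6\,7)\cdots(18\,19).
\]
Then $xw$ is a $19$-cycle. Choose four fixed points $a,b,c,d$ of $x$ which occur in this order along that cycle, and put $x_3=(a\,c)(b\,d)x$. This is an involution with three fixed points, and $x_3w$ is again a $19$-cycle. Write $(x_3w)^{-1}=x_1x_2$, where $x_1,x_2$ are involutions with one fixed point each. A point stabiliser has five cone points of order $2$ and one of order $3$. Its genus is $1$ by Riemann--Hurwitz.

Now let $\Lambda$ be admissible, put $O=\Hy/\Lambda$, and let $\tilde p$ lie over the point $p$ of order $3$. Only finitely many points $\tilde p'\neq\tilde p$ of $\Lambda\tilde p$ are within distance $L$ of $\tilde p$. It suffices to remove one of them by passing to an admissible subgroup which contains the stabiliser of $\tilde p$.

Finitely many non-separating simple closed geodesics cut $O$ into discs with at most one cone point each. So the segment $[\tilde p,\tilde p']$ crosses a lift of one of them, say $c$. By Lemmas \ref{lem:tf} and \ref{lem:block}, with $s=0$, there is a block covering $O$ in which $c$ lifts with degree one and has an $L$-collar. Cross-glue $O$ and this block along $c$. The result is a connected cover of $O$ with the same six cone points. The lift of our segment which starts at $p$ enters the collar and is too short to leave it. It therefore ends at a regular point, as required.
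\end{proof}

\begin{prop}\label{prop:branched}
Let $\Lambda$ be as in Lemma \ref{lem:far}, and let $c$ be a non-separating simple closed geodesic in $O=\Hy/\Lambda$. There is a closed $\Delta$-surface $\Sigma$ with a single cone point $p$, of angle $4\pi/3$, such that:
\begin{enumerate}
\item every geodesic segment from $p$ to $p$ is longer than $L$;
\item $\Sigma$ contains a copy $\tilde c$ of $c$, the surface $\Sigma\setminus(\tilde c\cup\{p\})$ is connected, and its holonomy group is all of $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Join the six cone points in pairs by disjoint arcs which avoid $c$. Let $\Sigma\to O$ be the double cover with these branch cuts, and let $\tilde c$ be one of the two lifts of $c$. The points of order $2$ become regular, and the point of order $3$ acquires angle $4\pi/3$. The first assertion follows from Lemma \ref{lem:far}. Since $O\setminus c$ is connected and contains branch points, its preimage is connected.

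Take a base point near $p$, and let $w$ be a small loop around the image of $p$ in $O$. Then $w^3$ exchanges the sheets and has trivial holonomy. The group $\Lambda$ is generated by the holonomies of loops which avoid the cone points and cross $c$ at most once. At least one of the two lifts of such a loop avoids $\tilde c$. Adding $w^3$ at either end, if necessary, turns this lift into a based loop with the same holonomy.
\end{proof}

\section{Bent Surfaces}

\subsection{Bending Elements}

Fix a non-trivial algebraic representation $\iota:\SO(q)\to\GL_N(\C)$. The group $H$ acts simply transitively on the orthonormal frames of $\Hy$. Fix a frame at a point $o$, and let $a_t$ be the translation by $t$ in the direction of its first vector. The eigenvalues of $\iota(a_{-t})$ are $e^{jt}$ with $j\in\Z$. Let $m\ge1$ be the largest such $j$, let $V_+$ be its eigenspace, and put $r=\dim V_+<N$.

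Choose a Hermitian norm on $\C^N$ which is invariant under the stabiliser of $o$ and makes these eigenspaces orthogonal. From now on,
\[
\kappa=2^{-m},\qquad L=2N\log(3/\kappa).
\]
Note that $N\ge3$, so $L>6$ and $e^L\ge12/\kappa^2$.

\begin{defn}
A matrix $z\in\GL_N(\C)$ is a \emph{bending element} along an axis $A$ if it commutes with the images under $\iota$ of all translations along $A$, and
\[
\|\iota(g)^{-1}z^{\pm1}\iota(g)-1\|\le\tfrac12\qquad\text{whenever }g\in H\text{ and }go\in A.
\]
\end{defn}

Given the commutation, the norm on the left does not depend on $g$. So every matrix which commutes with these translations and is close enough to $1$ is a bending element. The set of bending elements is closed under inversion and under conjugation by $\iota(\Delta)$.

\begin{defn}
A \emph{bent surface} is a closed connected $\Delta$-surface $S$ with a single cone point $p$, of angle $4\pi/3$, together with finitely many two-sided simple closed geodesics called \emph{walls}, such that:
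\begin{enumerate}
\item every geodesic segment from $p$ to $p$ is longer than $L$;
\item the walls have disjoint embedded $L$-collars which do not contain $p$;
\item each wall is identified with some $A/\langle h\rangle$ and is labelled by a bending element along $A$.
\end{enumerate}
\end{defn}

We allow $S$ to be non-orientable. The atlas and $\iota$ define a flat bundle over $S\setminus\{p\}$. Cut this bundle along each wall and reglue it by the label. The holonomy of the new bundle is a representation
\[
\rho:\pi_1(S\setminus\{p\})\cong F_n\to\GL_N(\C),\qquad n=2-\chi(S).
\]
We will show that it is $r$-primitive-stable.

\subsection{Axes of Separable Elements}

Let $Y$ be a finite connected graph with all valences at least $3$, and let $\gamma$ be a cyclically reduced edge loop. For a vertex $v$, let $W_v$ be the graph whose vertices are the half-edges at $v$ and whose edges are the turns taken by $\gamma$.

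\begin{lem}\label{lem:wh}
If every $W_v$ is connected and has no cut vertex, then $\gamma$ is not separable in $\pi_1(Y)$.
\end{lem}

\begin{proof}
For a rose this is Whitehead's lemma \cite{Sta}. It therefore suffices to show that the hypothesis survives the collapse of an edge with distinct ends $v,v'$. Let $e,e'$ be its half-edges, and delete a vertex $f$ from the new Whitehead graph, say $f\in W_v$. The subgraph $W_{v'}-e'$ is connected. Any remaining vertex of $W_v$ is joined to $e$ by a path in $W_v-f$. The last edge of this path records a passage of $\gamma$ through the collapsed edge, so it now leads into $W_{v'}-e'$.
\end{proof}

Let $S$ be a bent surface. Its Delaunay decomposition (see \cite{GGLSW}) consists of convex polygons inscribed in circles, with all vertices at $p$. All sides are longer than $L$. The angle $\beta$ between a side and the radius at one of its ends therefore satisfies $\cos\beta\ge\tanh(L/2)$. Since $L>6$, every corner has angle less than $\pi/12$. Let $D$ be the total number of corners.

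Let $Y$ be the dual graph, so that $\pi_1(Y)=F_n$, and let $X$ be the completion of the universal cover of $S\setminus\{p\}$. It is a tree of convex polygons, with dual tree $\tilde Y$. Each side separates $X$, and the link of each cone point is a line. As there are finitely many shapes of polygons, $X$ is a complete CAT(0) space and every element of $F_n$ acts semisimply \cite[I.7 and II.6.6]{BH}. A non-trivial $\gamma\in F_n$ translates a line $T_\gamma\subset\tilde Y$.

\begin{lem}\label{lem:axis}
Let $\gamma\ne1$ be separable.
\begin{enumerate}
\item At most $D$ edges of $T_\gamma$ are dual to sides issuing from any one cone point.
\item The element $\gamma$ translates a geodesic line $\ell\subset X$, and $\ell$ meets every side dual to an edge of $T_\gamma$.
\item If $\ell$ passes through a cone point, its angle there lies in $[\pi,17\pi/12]$.
\end{enumerate}
\end{lem}

\begin{proof}
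The edges dual to the sides at a cone point form a line in $\tilde Y$, which meets $T_\gamma$ in a connected set. If this set contains $D+1$ edges, then $\gamma$ takes the turn corresponding to every corner of every polygon. Each $W_v$ then contains a cycle through all its vertices, contrary to Lemma \ref{lem:wh}. This proves (1).

In particular $\gamma$ fixes no cone point. The action is free away from the cone points, so $\gamma$ translates a line $\ell$. Choose a polygon $P$ meeting $\ell$. The polygons $\gamma^jP$ meet $\ell$ and converge to the two ends of $T_\gamma$. This proves (2). It also shows that if the two ends of $\ell$ lie in different components of the complement of a side, then that side is dual to an edge of $T_\gamma$.

Suppose that $\ell$ passes through a cone point. Its two directions there are at distance at least $\pi$ in the link. Each side lying strictly between them meets $\ell$ only at the cone point, by convexity, and separates the ends of $\ell$. By (1) there are at most $D$ such sides. So the angle is at most that of $D+1$ consecutive corners, which is less than $4\pi/3+\pi/12$.
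\end{proof}

\subsection{Singular Values}

\begin{prop}\label{prop:ps}
The holonomy of a bent surface is $r$-primitive-stable.
\end{prop}

\begin{proof}
Identify $\C^N$ with the space of flat sections over the universal cover. In a chart, a frame $g\in H$ at a point $x$ gives a section $y$ the coordinates $\iota(g)^{-1}y$. Their norm $\|y\|_x$ is independent of the chart and the frame, and extends to the cone points. On a wall there are two values, within a factor $3/2$ of each other, and we may use either. These norms are equivariant, and they are uniformly comparable on any finite union of polygons.

Let $\gamma$ and $\ell$ be as in Lemma \ref{lem:axis}. Follow a segment of $\ell$ of length $t$, using the frame tangent to $\ell$. The coordinates evolve by $\iota(a_{-s})$, except when $\ell$ crosses a wall or passes through a cone point. These \emph{events} are at least $L$ apart, so their number $\nu$ is at most $t/L+1$.

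At each event the coordinates are multiplied by a matrix $M$. We claim that $\|M\|\le3/2$, and that the block of $M$ from $V_+$ to $V_+$ has smallest singular value at least $\kappa$. At a wall this follows from $\|M-1\|\le1/2$. At a cone point, $M$ is the image of a rotation through an angle $\phi$ with $|\phi|\le5\pi/12$, by Lemma \ref{lem:axis}(3). It is then unitary. Decomposing $\iota$ into symmetric powers shows that the block is the scalar $\cos^{2m}(\phi/2)\ge\kappa$.

Write $y=y_++y'$ with $y_+\in V_+$ and $y'\perp V_+$. If $\|y'\|\le(\kappa/3)\|y_+\|$, then
\[
\|(My)_+\|\ge\frac\kappa2\|y_+\|,\qquad\|My\|\le2\|y_+\|.
\]
So the ratio $\|y'\|/\|y_+\|$ is at most $4/\kappa$ just after the event. Before the next event it falls to at most $4e^{-L}/\kappa\le\kappa/3$. Let $E$ be the total change of coordinates along the segment. Applying this argument to vectors starting in $V_+$ gives
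\[
\sigma_r(E)\ge e^{mt}(\kappa/2)^\nu.
\]
The $r+1$ largest weights have sum at most $(r+1)m-1$. Taking the $(r+1)$-st exterior power gives
\[
\sigma_1(E)\cdots\sigma_{r+1}(E)\le e^{((r+1)m-1)t}(3/2)^{(r+1)\nu}.
\]
By the choice of $L$,
\begin{equation}\label{eq:gap}
\frac{\sigma_{r+1}(E)}{\sigma_r(E)}\le\frac{\sigma_1(E)\cdots\sigma_{r+1}(E)}{\sigma_r(E)^{r+1}}\le e^{-t}(3/\kappa)^{N\nu}\le e^{(L-t)/2}.
\end{equation}

It remains to compare segments with words. Use the basis of $F_n$ given by a maximal tree of $Y$, and fix a base polygon $P_0$. Let $u$ be a subword of a cyclically reduced separable word $\gamma$; after a cyclic permutation, it is a prefix. There are polygons $P,P'$ on $T_\gamma$, at bounded combinatorial distance from $P_0$ and $uP_0$, with at least $|u|$ edges of $T_\gamma$ between them. By Lemma \ref{lem:axis}(2) we can choose $x\in P\cap\ell$ and $x'\in P'\cap\ell$. The sides dual to these edges all meet $[x,x']$.

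There is $\delta>0$ such that a segment of length $\delta$ either meets at most one side or meets only sides issuing from one cone point. Lemma \ref{lem:axis}(1) therefore gives
\[
|u|\le D\bigl(d(x,x')/\delta+1\bigr).
\]
By equivariance of the norms, the singular values of $\rho(u)^{-1}$ agree up to bounded factors with those of the matrix $E$ of $[x,x']$. Hence \eqref{eq:gap} proves \eqref{eq:ps} for $u^{-1}$, with constants independent of $\gamma$. The set of words under consideration is closed under inversion, so we are done.
\end{proof}

\section{Prescribing the Image}

\begin{thm}\label{thm:crit}
Let $\Gamma<\GL_N(\C)$ be a finitely generated group containing $\iota(\Delta)$. Suppose that every element of $\Gamma$ is a product of bending elements which commensurate $\Gamma$. Then for every sufficiently large $n$ there is an $r$-primitive-stable epimorphism $F_n\to\Gamma$.
\end{thm}

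By Proposition \ref{prop:ps}, it suffices to construct bent surfaces with holonomy group $\Gamma$ and with every sufficiently negative Euler characteristic.

\subsection{The Construction}

Take $\Lambda,c,\Sigma,\tilde c$ from Proposition \ref{prop:branched}, and write $c=A/\langle h\rangle$. By Lemma \ref{lem:tf}, choose a torsion-free finite index subgroup $\Pi<\Lambda$ containing $h$. Fix a non-trivial $h_0\in\Pi$, with axis $A_0$.

\paragraph{Chains.}
Fix a finite generating set of $\Gamma$. For each generator $\gamma$, write $\gamma=z_1\cdots z_t$, where $z_i$ commensurates $\Gamma$ and is a bending element along an axis $A_i$. Put $A_{t+1}=A_0$. By inserting factors equal to $1$ along auxiliary axes, we may assume that consecutive axes in $A_0,\dots,A_{t+1}$ are at distance greater than $2L$. Put $g_0=1$ and $g_i=z_1\cdots z_i$. The group
\[
\Pi_\gamma=\{\pi\in\Pi:g_i\iota(\pi)g_i^{-1}\in\Gamma\text{ for all }i\}
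\]
has finite index in $\Pi$. Replace $h_0$ by a power lying in all the groups $\Pi_\gamma$. Choose non-trivial $h_i\in\Pi_\gamma$ with axis $A_i$ for $1\le i\le t$, and put $h_{t+1}=h_0$.

For large $j$, Lemma \ref{lem:block} gives blocks $B_i=\Hy/\Pi_i$, for $0\le i\le t$, with $\Pi_i<\Pi_\gamma$ and with curves
\[
c_i=A_i/\langle h_i^j\rangle,\qquad c_{i+1}=A_{i+1}/\langle h_{i+1}^j\rangle.
\]
The \emph{chain} $B_0\cdots B_i$ is obtained by cross-gluing consecutive blocks along $c_1,\dots,c_i$.

\paragraph{The hub.}
Let $b=1+\sum_\gamma(t+3)$, where $t$ depends on $\gamma$. Choose $\delta_1,\dots,\delta_b\in\Pi$ so that $A$ and the axes $\delta_lA_0$ satisfy the hypotheses of the second part of Lemma \ref{lem:block}, with $h$ as the distinguished element. For large $j$ we obtain a block $B$ containing a copy of $c$ and $b$ copies of $c_0$. We call the latter \emph{ports}. Cross-glue $B$ to $\Sigma$ along $c$ and $\tilde c$.

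For each generator $\gamma$, attach the following, using a different port for every gluing:
\begin{itemize}
\item for each $0\le i\le t$, a copy of the chain $B_0\cdots B_i$, cross-glued to $B$ along $c_0$ only;
\item one more copy of $B_0\cdots B_t$, cross-glued to $B$ along both $c_0$ and $c_{t+1}$.
\end{itemize}
We call these the \emph{open} chains and the \emph{closed} chain of $\gamma$. One port remains.

\paragraph{The tail.}
Form a pair of pants from two regular right-angled hexagons. Glue two cuffs together edge to edge, and close the third by the antipodal map. This gives a closed $\Delta$-surface $Q$ with $\chi(Q)=-1$ and a two-sided non-separating geodesic $a$. For $k\ge1$, let $Q_k$ be its $k$-fold cyclic cover dual to $a$. It has Euler characteristic $-k$ and contains a non-separating copy of $a$.

Let $\hat\Pi<\Delta$ be the fundamental group of the orientable double cover of $Q$. We may suppose that the power $h_0$ chosen above also lies in $\hat\Pi$. Apply the second part of Lemma \ref{lem:block} to $\hat\Pi$, with the element representing $a$ and a suitable conjugate of $h_0$. We obtain a block $B'$ containing copies of $a$ and $c_0$. Cross-glue $B'$ to the last port, and cross-glue $Q_k$ to $B'$ along $a$.

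One large value of $j$ works for all these blocks. We obtain a closed connected $\Delta$-surface $S_k$, with $\chi(S_k)=\chi_0-k$ for a constant $\chi_0$. Its only cone point is $p$. Every piece used in the construction remains connected after its cuts are made.

\paragraph{The flat bundle.}
Give each copy of $B_i$ the flat bundle $(\Hy\times\C^N)/\Pi_i$, where $\pi\in\Pi_i$ acts on $\C^N$ by $g_i\iota(\pi)g_i^{-1}$. Give $\Sigma\setminus\{p\}$, $B$, $B'$ and $Q_k$ the bundles defined by $\iota$. Glue them by the following maps.
\begin{itemize}
\item Between $B_{i-1}$ and $B_i$, use the identity of $\C^N$. This is equivariant because $z_i$ commutes with $\iota(h_i)$.
\item At the last end of the closed chain, map $B_t$ to its port by $(x,y)\mapsto(\delta_lx,\iota(\delta_l)\gamma^{-1}y)$. This is equivariant because $g_t=\gamma$.
\item At every other gluing, use $\iota(\delta)$, where $\delta\in\Delta$ identifies the two curves. Outside the tail, $\delta\in\Lambda$.
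\end{itemize}
All transition matrices lie in $\Gamma$, so the holonomy $\rho$ takes values in $\Gamma$.

\subsection{The Holonomy Group}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
On each copy of $B_i$, change coordinates to $g_i^{-1}y$. The bundle becomes the one defined by $\iota$, reglued by $z_i^{\pm1}$ along the two seams between $B_{i-1}$ and $B_i$. No other jumps remain. These seams have disjoint $L$-collars by Lemma \ref{lem:block}. A geodesic segment of length at most $L$ from $p$ to $p$ cannot leave $\Sigma$, because it would have to enter the collar of $c$ in $B$. By Proposition \ref{prop:branched}, there is no such segment. Hence $S_k$ is a bent surface with holonomy $\rho$, and $\rho$ is $r$-primitive-stable.

We now return to the original coordinates, and show that $\Gamma'=\rho(F_n)$ is all of $\Gamma$. Take the base point in $\Sigma$. By Proposition \ref{prop:branched}(2),
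\[
\iota(\Lambda)\subset\Gamma'.
\]
A \emph{standard chart} on a piece is a local lift to $\Hy$ with the given trivialisation of the bundle. Parallel transport within a piece, read in standard charts at both ends, lies in the holonomy group of the uncut piece. This group is contained in $\iota(\Lambda)$ for $\Sigma$ and $B$. For a copy of $B_i$ it is $\Gamma_i=g_i\iota(\Pi_i)g_i^{-1}$.

Fix a generator $\gamma$. We claim that $\Gamma_i\subset\Gamma'$ for all $i$, and argue by induction. Consider the open chain $B_0\cdots B_i$. Both seams of its last block can be reached from the base point through $\Sigma,B,B_0,\dots,B_{i-1}$. By induction, parallel transport along these paths lies in $\Gamma'$, when read at the end in the standard charts used for the gluing.

A loop in $B_i$ which meets $c_i$ only at its endpoints becomes a path from seam to seam. Closing it up with the paths just chosen gives a loop in $S_k\setminus\{p\}$. Its holonomy in $B_i$ therefore lies in $\Gamma'$. Such loops generate $\pi_1(B_i)$, and this copy of $B_i$ has no other cut. This proves the claim.

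Finally, take a loop which enters the closed chain of $\gamma$ at $B_0$ and leaves it at $B_t$. Its holonomy is a product of elements of $\iota(\Lambda)$ and of the groups $\Gamma_i$, together with exactly one factor $\gamma^{\pm1}$. Thus $\gamma\in\Gamma'$, and $\Gamma'=\Gamma$.

The rank of the free group is $n=2-\chi_0+k$, and $k\ge1$ is arbitrary.
\end{proof}

\section{Arithmetic Groups}

Let $\Gamma=\bG(\mathcal O)\subset\GL_N(\C)$ be as in Theorems \ref{thm:main} and \ref{thm:ps}. This group is finitely generated and is commensurated by $\bG(K)$. The root system of $\bG$ contains $A_2$. In rank at least $3$ we take a subdiagram of the Dynkin diagram, and in type $G_2$ we take the long roots. This gives a homomorphism $\SL_3\to\bG$ over $\Z$. Let $\iota$ be its restriction to $\SO(q)$. Then $\iota(\Delta)\subset\Gamma$.

Let $\mathcal B$ be the group generated by the bending elements which commensurate $\Gamma$. It is normalised by $\iota(\Delta)$.

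\begin{prop}\label{prop:gen}
We have $\bG(K)\subset\mathcal B$.
\end{prop}

\begin{proof}
We begin with an observation. Suppose that $\xi\in\mathrm{Lie}(\bG)(\Q)$ is nilpotent and is fixed by the translations along some axis. Then $\exp(K\xi)\subset\mathcal B$, because $\exp(t\xi/j)$ is a bending element for $t\in K$ and large $j$. We now consider three cases.

\emph{Rank at least $3$.} The chosen subdiagram defines opposite proper parabolic subgroups. Their unipotent radicals $U^\pm$ are normalised by $\SO(q)$. Every irreducible representation of $\SO(q)$ over $\Q$ is a space of harmonic polynomials, and contains a non-zero rational vector fixed by the translations along a given axis. By Zariski density, the $\Delta$-translates of this vector span the representation.

Hence $\mathrm{Lie}(U^\pm)$ is spanned by vectors $\xi$ to which the observation applies. The groups $\exp(K\xi)$ generate the abelianisation of the nilpotent group $U^\pm(K)$, so they generate $U^\pm(K)$. Finally, $U^+(K)$ and $U^-(K)$ generate $\bG(K)$, since $\bG$ is split, simple and simply connected.

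\emph{Type $G_2$.} As an $\SL_3$-module, the Lie algebra is $\mathfrak{sl}_3\oplus V\oplus V^*$, where $V$ is the standard module. The vectors
\[
(2,0,1),\qquad(-2,0,1),\qquad(0,2,1)
\]
form a basis of $V$. Each has $q=1$, and any two span an indefinite plane. So each of them, and each vector of the dual basis, is fixed by the translations along some axis. These six vectors span the short root spaces for the torus which is diagonal in this basis. By the observation, $\mathcal B$ contains the short root groups. In characteristic zero these generate $\bG(K)$.

\emph{Type $A_2$.} First consider the standard representation. For $e\in\Q^3$ with $q(e)>0$ and $\lambda\in K^\times$, let $z(e,\lambda)$ multiply $e$ by $\lambda$ and fix $e^\perp$ pointwise. It lies in $\GL_3(K)$, so it commensurates $\Gamma$. It commutes with the translations along $e^\perp$, so it is a bending element when $\lambda$ is close to $1$. Every positive rational number is a product of rational numbers close to $1$. Thus $z(e,\lambda)\in\mathcal B$ for all $\lambda\in\Q_{>0}$.

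Let $e_1,e_2,e_3$ be the standard basis. On the plane spanned by $e_1,e_2$ we compute
\[
z(e_1+e_2,3)\,z(e_2,\tfrac34)\,z(e_1-e_2,5)
=\begin{pmatrix}2&1\\1&2\end{pmatrix}
\begin{pmatrix}1&0\\0&\frac34\end{pmatrix}
\begin{pmatrix}3&-2\\-2&3\end{pmatrix}
=\begin{pmatrix}\frac92&-\frac74\\0&\frac52\end{pmatrix}.
\]
Multiplying by positive diagonal matrices, we find a non-trivial elementary matrix $E_{12}(b)$ in $\mathcal B$. Conjugating by $z(e_1,\lambda)$, for $\lambda\in K$ close to $1$, and taking products and inverses gives all of $E_{12}(K)$.

A non-trivial translation $\delta\in\Delta$ along $e_1^\perp$ fixes $e_1$, and $e_2,\delta e_2$ span $e_1^\perp$. So $E_{12}(K)$ and its conjugate by $\delta$ generate all transvections over $K$ with image $Ke_1$. The $\Delta$-orbit of $e_1$ contains a basis. Hence $\mathcal B$ contains all elementary matrices in that basis, and these generate $\SL_3(K)$.

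For another representation of $\SL_3$, extend it to $\GL_3$ by letting the scalars act by a character on each irreducible summand. The same argument then applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ps}]
By Proposition \ref{prop:gen} and Theorem \ref{thm:crit}, for every large $n$ there is an $r$-primitive-stable epimorphism $\rho:F_n\to\Gamma$. For the standard representation of $\SL_d$, the representation $\iota$ is the sum of the standard representation of $\SO(q)$ and trivial ones, so $r=1$.

Let $\gamma\ne1$ be separable. Apply \eqref{eq:ps} to the powers of a cyclically reduced conjugate of $\gamma$. The eigenvalues of $\rho(\gamma)$, ordered by decreasing modulus, then satisfy
\[
|\lambda_r(\rho(\gamma))|\ge e^c\,|\lambda_{r+1}(\rho(\gamma))|.
\]
So $\rho(\gamma)$ is not unipotent, and it lies outside a fixed neighbourhood of the identity. Thus every proper free factor is mapped isomorphically onto a discrete subgroup of $\GL_N(\C)$ with no non-trivial unipotent element. Every finite index subgroup of $\Gamma$ contains a non-trivial unipotent element, so this image has infinite index.
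\end{proof}

\end{document}
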